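\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\lam}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ht}{Ht}
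\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}

\begin{document}

\title[Quotients of flag varieties]{Manin's conjecture for reductive quotients of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational points of bounded height on quotients of split flag varieties of any type by split reductive groups, over any number field. When there is no unstable divisor, we prove equidistribution outside a thin set on the locus where the action is free. This gives Manin's conjecture, with Peyre's constant, for the free projective quotients by special groups. It also gives an asymptotic formula for the integral points of the space of configurations of $n$ flags in any split simple group, for $n$ large.
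\end{abstract}

\maketitle

\section{Introduction}

A point of $\IP^n(\IQ)$ is a primitive integer vector up to sign, so counting points of bounded height on $\IP^n$ is a lattice point problem. Manin's conjecture, in the form given by Peyre, predicts the answer for a smooth projective variety $X$ of Fano type: outside a thin set, the number of points of anticanonical height at most $\cB$ should be asymptotic to $c\,\cB(\log \cB)^{r-1}$, where $r$ is the Picard rank and $c$ is explicit \cite{FMT}, \cite{Pe}, \cite{Pe2}. This is known for flag varieties \cite{FMT}, \cite{Pe}, for toric varieties \cite{BT}, \cite{Sal}, and for large classes of equivariant compactifications \cite{CLT}, \cite{GMO}, \cite{Eq}. All these varieties have a dense orbit. Without one, the main tools are the circle method and explicit equations for a universal torsor; see \cite{BDW} for a recent treatment of the latter. The basic example is the split quintic del Pezzo surface \cite{Bre}, which is the quotient of the flag variety $(\IP^1)^5$ by $\mathrm{PGL}_2$.

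In this paper we treat the quotients of an arbitrary split flag variety by a reductive group $G$ (Theorem \ref{main} and Corollary \ref{manin}). Our main interest is in the case where $G$ is not commutative and the flag variety is not of type $A$. No group is required to act on the quotient and no equations are used. To our knowledge the conjecture was open for this class of varieties.

The count is an integral over the adelic quotient of $G$, and the difficulty is that the cusp contributes to the main term. In Section 3 we bound the number of points in each Bruhat cell, uniformly in the cusp. In Section 4 we show that a direction of the cusp which is not negligible defines a generically finite cover of $X$. The covers of degree at least two give the thin set. Those of degree one come from Harder--Narasimhan filtrations, and their directions fill the dual of the effective cone exactly once. In Section 5 we prove equidistribution along these directions, and in Section 6 we conclude. The Appendix contains the sieve used in Section 5.

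Several ideas come from earlier work. Averaging over a Siegel set and sorting the points in the cusp by their vanishing coordinates is the method of Bhargava \cite{Bh}, \cite{BSW}. The inequality in Lemma \ref{BK} is the one behind the product of Belkale and Kumar \cite{BK}, and our pairs of degree one are a variant of the well covering pairs of Ressayre \cite{Re}. Counting with respect to all heights at once was proposed by Peyre \cite{Pe2}.

\medskip

\noindent\textit{Notation}. We work over a number field $k$ with ring of ad\`eles $\Ad$, and we fix an embedding $k\subset\IC$. For a linear algebraic group $H$ we write $[H]=H(\Ad)/H(k)$, and $H(\Ad)^1$ is the subgroup on which all characters have norm one. Adelic spaces carry their Tamagawa measures.

If $T$ is a split torus and $\lam\in X_*(T)_\IR$, then $a_\lam\in T(\Ad)$ is the element which is trivial at the finite places, has the same positive real coordinates at all infinite places, and satisfies $|\chi(a_\lam)|=e^{\lan\chi,\lam\ran}$. If an element $a$ multiplies the measure of $A(\Ad)$ by a constant, we call this constant $|a|_A$. A function or a form $f$ has \textit{weight} $\chi$ if $g^*f=\chi(g)f$, and then $\lan\chi,\lam\ran$ is its \textit{$\lam$-weight}.

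A set of rational points is \textit{thin} if it is contained in a finite union of proper closed subsets and of images of rational points under generically finite dominant morphisms, of degree at least two, from irreducible varieties. Implied constants may depend on the varieties and on the compact sets involved. The letter $\delta$ denotes a positive constant which may decrease from line to line.

\section{Flag quotients}

In this Section we define the varieties to be studied, give examples and state the main result.

Let $\bG$ be a split, semisimple, simply connected group with simple roots $\alpha_i$, fundamental weights $\omega_i$ and half sum of positive roots $\rho$. For a set $I$ of simple roots let $Q_I$ be the standard parabolic subgroup, $Q^1_I$ its derived group, $\bM_I$ the derived group of its Levi subgroup, and $\rho_I$ the half sum of the positive roots of $\bM_I$. We call
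$$V^I:=\bG/Q_I^1$$
the \textit{cone} over the flag variety $\bG/Q_I$. Fix $I$ and write $Q=Q_I$, $V=V^I$, $Y=\bG/Q$. Then $V\to Y$ is a torsor under $S=Q/Q^1$. The $\omega_j$ with $j\notin I$ form a basis of $X^*(S)$, and the images of the $\alpha_j^\vee$ form the dual basis.

We will use the following standard facts. The cone $V$ is a locally closed subvariety of a sum of fundamental representations, and the weights of $S$ in $k[V]$ are the nonnegative combinations of the $\omega_j$. It has only constant units, its Picard group is trivial, and $V(\IC)$ is $2$-connected. The groups $\bG(k)$ and $\bG(\Ad)$ are transitive on $V(k)$ and $V(\Ad)$. For $I\subset I'$, the fibres of $V^I\to V^{I'}$ are cones for the group $\bM_{I'}$.

Let $R$ be the quotient of $\bG\times S$ which acts faithfully on $V$. The $\bG$-invariant volume form $\omega$ on $V$ has a weight $\kappa\in X^*(R)$, whose restriction to $S$ is $\kappa_Y=2\rho-2\rho_I$.

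\begin{definition}\label{def}
A \textit{flag quotient} is given by a split connected reductive subgroup $G\subset R$ with simply connected derived group, a $G$-stable open subset $V_X\subset V$, and a $G$-torsor $\pi:V_X\to X$, such that:
\begin{enumerate}
\item $V\setminus V_X$ has codimension at least two;
\item $X$ is an open subset, with complement of codimension at least two, of a projective variety $\overline X$ of positive dimension which is geometrically normal and $\IQ$-factorial.
\end{enumerate}
\end{definition}

For $G=S$ we recover $Y$. If a reductive subgroup of $\bG$ acts on $Y$, we take for $G$ the group generated by its image and by $S$. Condition (1) then says that the points of $Y$ which are not stable, or have nontrivial stabilizer in $G/S$, contain no divisor.

\begin{example}\label{lag}
Let $\mathrm{SL}_2$ act on the symplectic space $k^2\otimes k^m$, where $k^m$ carries a nondegenerate quadratic form. Let $Y$ be the product of $n$ copies of its Lagrangian Grassmannian, with the anticanonical polarization, and assume that $mn\geq5$ is odd. A point $(E_1,\dots,E_n)$ is unstable if and only if
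$$\textstyle\sum_a\dim\big(E_a\cap(l\otimes k^m)\big)>mn/2$$
for some line $l\subset k^2$. Equality cannot occur, so semistable points are stable. The unstable locus has codimension at least $(mn+1)/2-1\geq2$. A subspace fixed by a noncentral semisimple element of $\mathrm{SL}_2$ is fixed by the torus containing it, so $\mathrm{PGL}_2$ acts freely on the stable locus. The quotient $X$ is a flag quotient with $G^{\rm der}=\mathrm{SL}_2$. It is a smooth Fano variety of Picard rank $n$ and dimension $nm(m+1)/2-3$.
\end{example}

\begin{example}\label{conf}
Let $G_0$ be any split, almost simple, simply connected group with Borel subgroup $B_0$, acting diagonally on $Y=(G_0/B_0)^n$. Choose a polarization close to the anticanonical one, for which no fundamental coweight has weight zero at a fixed point. Then semistable points are stable, and the quotient $\overline X$ is $\IQ$-factorial. If a point is unstable or has nontrivial stabilizer in $G_0^{\rm ad}$, then a fixed positive proportion of its coordinates lie in a proper subvariety taken from a bounded family. Hence for $n$ large the image $X$ of the free locus is a flag quotient. Its effective cone is the saturated tensor cone studied in \cite{BK}. Over any field, every point of $X$ lifts to $V_X$, because the corresponding $G_0^{\rm ad}$-torsor has a reduction to a Borel subgroup.
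\end{example}

\begin{lemma}\label{pic}
For a flag quotient we have $\Pic X=\Pic X_\IC=X^*(G)$. The class $-K_X$ corresponds to $\kappa$, and it is big on $\overline X$.
\end{lemma}

\begin{proof}
The first assertions follow by descent, the sections of $\theta\in X^*(G)$ being the functions of weight $\theta$ on $V$. Thus the Cox ring of $\overline X_\IC$ is $\IC[V]^{G^{\rm der}}$. It is factorial, and it has rational singularities by \cite{KR} and \cite{Bou}. So it is Gorenstein and canonical. A $\IQ$-factorial projective variety with finitely generated log terminal Cox ring is of Fano type \cite{GOST}, and in particular has big anticanonical class.
\end{proof}

Let $\fa_G=\mathrm{Hom}(X^*(G),\IR)$, with the Lebesgue measure given by its lattice, and let $r=\dim\fa_G$. Let $C\subset\fa_G$ be the dual of the effective cone, and set
$$\alpha(X)=\frac1{(r-1)!}\int_Ce^{-\lan\kappa,\beta\ran}\,d\beta .$$
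An adelic metric on $-K_X$ defines a height $\Ht$ on $X(k)$ and Peyre's Tamagawa measure $\tau$ on $X(\Ad)$ \cite{Pe}. The set $X_\pi:=\pi(V_X(\Ad))$ is open and closed in $X(\Ad)$. Functions on it are extended by zero.

\begin{theorem}\label{main}
Let $X$ be a flag quotient. There is a thin set $Z\subset X(k)$ such that, for every adelic metric on $-K_X$ and every $f\in C_c(X_\pi)$,
$$\sum_{\substack{x\in X(k)\setminus Z\\ \Ht(x)\leq\cB}}f(x)=\Big(\alpha(X)\int f\,d\tau+o(1)\Big)\,\cB(\log\cB)^{r-1}\qquad(\cB\to\infty).$$
\end{theorem}

If $G^{\rm der}$ is a product of special linear and symplectic groups, or if $k$ is totally imaginary, then $H^1(k_v,G)$ is trivial at every place, and $X_\pi=X(\Ad)$. Taking $f=1$ we obtain the following.

\begin{corollary}\label{manin}
Let $X$ be a projective flag quotient. Assume that $G^{\rm der}$ is a product of special linear and symplectic groups, or that $k$ is totally imaginary. Then the Manin--Peyre conjecture holds for $X$:
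$$\#\{x\in X(k)\setminus Z:\Ht(x)\leq\cB\}\sim\alpha(X)\,\tau(X(\Ad))\,\cB(\log\cB)^{r-1},$$
and these points are equidistributed with respect to $\tau$.
\end{corollary}

\begin{remark}
If $X\neq\overline X$, as may happen in Example \ref{conf}, the Theorem gives an asymptotic formula for the integral points of $X$ in compact archimedean regions. For the set of all rational points of $\overline X$ it gives the lower bound with constant $\alpha(X)\tau(X_\pi)$. We do not prove an upper bound for that larger set.
\end{remark}

The proof uses two known results, which we state here. The first combines the Hasse principle with Weil's conjecture on Tamagawa numbers; see \cite{CT}, \cite{San}, \cite{Ko} and \cite{PR}. For the second see \cite{BL}, Section 3.

\begin{lemma}\label{tam}
Let $H$ be a connected linear algebraic group whose reductive quotient is an extension of a split torus by a simply connected semisimple group. Then $H(\Ad)^1/H(k)$ has volume one, $H^1(k_v,H)$ is trivial for finite $v$, and the map $H^1(k,H)\to\prod_{v|\infty}H^1(k_v,H)$ is bijective.
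\end{lemma}

\begin{lemma}\label{thin}
Let $A$ be smooth and geometrically integral. A thin subset of $A(k)$ meets each compact set of finite adelic points in a set whose closure has measure zero.
\end{lemma}

\section{Points in Bruhat cells}

In this Section we bound the number of rational points of a Bruhat cell which lie in a translate of a compact set.

Fix a split maximal torus and a Borel subgroup $T\subset B\subset G$, and a split maximal torus $\bT\supset T$ of $R$. Let $\fa=X_*(T)_\IR$, let $\fa^+$ be the dominant cone and $\pr:\fa\to\fa_G$ the projection. Let $2\rho_G$ be the sum of the positive roots of $G$. The roots of $R$ cut $\fa^+$ into finitely many closed cones $\fc$ of full dimension. For each $\fc$ choose a Borel subgroup $\bB=\bT\bU$ of $R$ for which $\fc$ is dominant; it contains $B$. Moving the base point of $V$, we may assume that $Q$ is standard for $\bB$. This does not change $S$ or its basis.

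The orbits of $\bB$ in $V$ are the sets $V_w=\bU S\dot w$. Here $w$ runs over the minimal coset representatives in the Weyl group, and $\dot w\in V(k)$ lies over $wQ\in Y$. We call the pair $(\fc,w)$ a \textit{cell}. The torus $\bT$ acts on $S\dot w$ through a homomorphism $\bT\to S$. We denote the image of $\lam\in\fa$ by $\lam_w$, and we put $z_\lam=a_{\lam_w}\in S(\Ad)$. Let $d_w$ and $n_w$ be the sums of the weights of $T$ on the tangent space and on the normal space of $\bB wQ/Q\subset Y$ at $wQ$. Since $a_\lam z_\lam^{-1}$ fixes $S\dot w$,
\begin{equation}\label{kappa}
\lan\kappa,\lam\ran=\lan\kappa_Y,\lam_w\ran+\lan d_w+n_w,\lam\ran .
\end{equation}

Let $\Phi_w$ be the set of positive roots $\gamma$ of $\bG$ with $w\gamma<0$, and let $w_I$ be the longest element of the Weyl group of $\bM_I$. For $\gamma\in\Phi_w$ the root $w_I\gamma$ is positive, so
\begin{equation}\label{bgamma}
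b_\gamma:=\lan\kappa_Y,\gamma^\vee\ran-\lan\rho,\gamma^\vee\ran-1=\lan\rho,w_I\gamma^\vee\ran-1\geq0 .
\end{equation}
We have $b_\gamma=0$ exactly when $w_I\gamma$ is a simple root $\alpha_j$. In that case $j\notin I$, and $\gamma^\vee$ and $\alpha_j^\vee$ have the same image in $X_*(S)$. Let $J_w$ be the set of these $j$, and let $C_w\subset X_*(S)_\IR$ be the cone spanned by the $\alpha_j^\vee$ with $j\in J_w$. Since $ww_I\alpha_j<0$ for all $j\in I\cup J_w$, the closure of $V_w$ is a union of fibres of $V\to V^{I\cup J_w}$.

\begin{lemma}\label{avg}
Let $\bP=\bL\bN\supset\bB$ be a parabolic subgroup of $R$ with $\bT\subset\bL$, and let $\lam\in\fa$ be orthogonal to the roots of $\bL$. Let $E$ be an $\bN(k)$-stable set of rational points of $\bP\dot w$. Then, for every measurable $\varphi\geq0$ on $V(\Ad)$,
$$\int_{[\bN]}\sum_{v\in E}\varphi(a_\lam^{-1}nv)\,dn=e^{\lan d_w,\lam\ran}\int_{[\bN]}\sum_{v\in E}\varphi(z_\lam^{-1}nv)\,dn .$$
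\end{lemma}

\begin{proof}
Unipotent groups have trivial cohomology and Tamagawa number one. So both sides unfold to sums of integrals over the adelic points of $\bN$-orbits. The element $a_\lam z_\lam^{-1}$ normalizes $\bN$ and fixes $\bL\dot w$ pointwise. Hence it preserves each orbit $\bN l\dot w$, and it multiplies the invariant measure of this orbit by $e^{\lan d_w,\lam\ran}$.
\end{proof}

\begin{proposition}\label{cell}
Let $\Omega\subset V(\Ad)$ be compact. For $\lam\in\fc$ we have
$$\#\big(V_w(k)\cap a_\lam\Omega\big)\ll\exp\big(\lan\kappa-n_w,\lam\ran-\delta\dist(\lam_w,C_w)\big).$$
\end{proposition}

\begin{proof}
Let $h:V(\Ad)\to X_*(S)_\IR$ be the logarithm of the norm of the torus component in the Iwasawa decomposition. Conjugation by $a_\lam^{-1}$ keeps a fundamental domain for $[\bU]$ bounded. So our number is at most the left hand side of Lemma \ref{avg}, for $\bP=\bB$, $E=V_w(k)$, and $\varphi$ the characteristic function of a larger compact set. Since $S(\Ad)$ acts properly, the right hand side is
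$$\ll e^{\lan d_w,\lam\ran}\operatorname{vol}\{y\in(\bU\dot w)(\Ad):h(y)=\lam_w+O(1)\}.$$
Identify $\bU\dot w$ with the unipotent group with roots $-\Phi_w$. Then $h$ is the image in $X_*(S)_\IR$ of the Iwasawa height $\tilde h$ of $\bG$. The Gindikin--Karpelevich formula \cite{La} states that, up to a constant factor,
$$\int e^{-\lan s+\rho,\tilde h(u)\ran}\,du=\prod_{\gamma\in\Phi_w}\frac{\xi(\lan s,\gamma^\vee\ran)}{\xi(\lan s,\gamma^\vee\ran+1)}$$
for $s$ sufficiently dominant, where $\xi$ is the completed zeta function of $k$. By the case of $\mathrm{SL}_2$, the function $\xi(s)/\xi(s+1)$ is the Laplace transform of a positive measure on $[0,\infty)$. By Ikehara's theorem this measure gives mass $O(e^t)$ to $[t,t+1]$. Therefore the volume above is
$$\ll\sum_t\exp\Big(\sum_\gamma t_\gamma(\lan\rho,\gamma^\vee\ran+1)\Big)\ll e^{\lan\kappa_Y,\lam_w\ran}\sum_t\exp\Big(-\sum_\gamma b_\gamma t_\gamma\Big).$$
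Here $t$ runs over the vectors of nonnegative integers with $\sum t_\gamma\gamma^\vee=\lam_w+O(1)$ in $X_*(S)_\IR$. The coordinates with $b_\gamma>0$ determine the others up to $O(1)$, and their sum is at least $\delta\dist(\lam_w,C_w)-O(1)$. So the last sum is $O(e^{-\delta\dist(\lam_w,C_w)})$, and we conclude by \eqref{kappa}.
\end{proof}

\section{Critical pairs}

In this Section we study the directions in which the bound of Proposition \ref{cell} is not offset by the small volume of the cusp, and we define the set $Z$.

An element $\lam\in\fa^+$ grades the Lie algebras $\fg\subset\fr$ of $G$ and $R$. Let $P=LN$ and $\bP=\bL\bN$ be the parabolic subgroups with Lie algebras $\fp=\fg_{\geq0}$ and $\fr_{\geq0}$, where $L$ and $\bL$ are the centralizers of $\lam$. The normal space $\mathcal N_v$ of a $\bP$-orbit at a point $v$ is a quotient of $\fr$, and we filter it by the images of the $\fr_{\geq s}$. This filtration is $\bP$-equivariant, and the map $\fg/\fp\to\mathcal N_v$ respects the filtrations. We call a cell \textit{dominant} if $GV_w$ is dense in $V$, and we put $\epsilon_w=2\rho_G+n_w$.

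\begin{lemma}\label{BK}
Let $(\fc,w)$ be dominant, let $\lam\in\fc$ and $\cO=\bP\dot w$. Then $\lan\epsilon_w,\lam\ran\geq0$. If equality holds, then the graded pieces of $\fg/\fp$ and of $\mathcal N_v$ have the same dimensions, and $G\times^P\cO\to V$ is generically finite.
\end{lemma}

\begin{proof}
For general $v\in V_w$ the map $\fg/\fp\to\mathcal N_v$ is surjective. So
$$\dim\fg/\fg_{\geq s}\geq\dim\mathcal N_v/(\mathcal N_v)_{\geq s}\qquad(s\leq0).$$
The integral over $s\leq0$ of the left hand side is $\lan2\rho_G,\lam\ran$. The right hand side may be computed at $\dot w$, and its integral is $-\lan n_w,\lam\ran$. In the case of equality the two step functions coincide.
\end{proof}

\begin{definition}
For a dominant cell set
$$F_{\fc,w}=\{\lam\in\fc:\lan\epsilon_w,\lam\ran=0,\ \lam_w\in C_w\}.$$
A \textit{critical pair} is a pair $(\lam,\cO)$ with $\lam\in F_{\fc,w}$ and $\cO=\bP\dot w$ for some dominant cell. Its \textit{degree} is the degree of $G\times^P\cO\to V$.
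\end{definition}

Let $(\lam,\cO)$ be a critical pair. For $m\in X^*(S)$ let $f_m$ be the function $us\dot w\mapsto m(s)$ on $V_w$. It has $\lam$-weight $\lan m,\lam_w\ran$. The restriction to $V_w$ of a regular function on $V$ is a sum of products of an $f_m$, with $m$ dominant, and a polynomial on $\bU\dot w$. Therefore
\begin{equation}\label{pos}
\text{a function in $\IC[V]$ of negative $\lam$-weight vanishes on $V_w$.}
\end{equation}
Applying this to the $G$-semi-invariants, we see that $\pr\lam\in C$.

Let $J\subset J_w$ be the set of $j$ with $\lan\omega_j,\lam_w\ran>0$. Let $w'$ be the image of $\dot w$ in $V'=V^{I\cup J}$, let $W=\bL w'$, and let $\Sigma\subset V$ be the preimage of $\bP w'$. The closure of $\cO$ is a union of fibres of $V\to V'$, so $\cO$ is open and dense in the smooth variety $\Sigma$. Let $T_\lam$ be the smallest subtorus of $T$ with $\lam\in X_*(T_\lam)_\IR$. It fixes $W$ pointwise. Embed $V'$ in a sum of fundamental representations. The projection to the $T_\lam$-fixed subspace sends $nlw'$ to $lw'$, so it defines a $\bP$-equivariant morphism
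$$q:\Sigma\to W .$$
A fibre $A$ of $q$ is the preimage in $V$ of an $\bN$-orbit in the quasi-affine variety $V'$. Hence $A$ is closed in $V$, and it is isomorphic to the product of an affine space and a cone. It is stable under $T_\lam$ and has only constant units. Therefore
\begin{equation}\label{unit}
\text{a semi-invariant which is a unit on some fibre of $q$ has $\lam$-weight $0$.}
\end{equation}

\begin{proposition}\label{struct}
Let $(\lam,\cO)$ be a critical pair of degree one.
\begin{enumerate}
\item There is a dense $L$-stable open subset $W^*\subset W$ such that, with $\Sigma^*=q^{-1}(W^*)$, the map $G\times^P\Sigma^*\to V$ is an open immersion. Its image $V^*$ satisfies $V^*\cap\Sigma=\Sigma^*$.
\item If $\pr\lam$ is in the interior of $C$, then $W^*$ can be chosen to be a single $L$-orbit, with $V\setminus V^*$ of codimension at least two. The stabilizer $H\subset P$ of a point of $W^*(k)$ then satisfies the hypothesis of Lemma \ref{tam}, and $X^*(H)=X^*(G)$.
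\end{enumerate}
\end{proposition}

\begin{proof}
(1) The map $G\times^P\Sigma\to V$ is \'etale at $v\in\Sigma$ if and only if $\fg/\fp$ maps isomorphically to the normal space of $\bP w'$ at the image of $v$. By Lemma \ref{BK} this can be tested on the associated graded spaces. As $\bN$ acts trivially on $\operatorname{gr}\fr$, the condition depends only on $q(v)$. Let $W^*$ be the set where it holds. An \'etale birational morphism is an open immersion. Since $G\times^P\Sigma$ is irreducible and separated, no further point of it maps to $V^*$.

(2) Consider a $G$-stable prime divisor of $V_\IC$. Its equation has a weight $\theta$, and $\lan\theta,\lam\ran>0$ because $\pr\lam$ is interior. By \eqref{unit} the divisor meets every fibre of $q$. It follows that $V\setminus V^*$ contains no divisor, and that $W^*$ contains no $L$-stable divisor. Thus $W^*$ has no nonconstant invariant rational function. By Rosenlicht's theorem it has an open orbit, whose complement has codimension at least two. Replace $W^*$ by this orbit.

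Now $V^*=G\times^HA$, where $A$ is a fibre of $q$. Both $V^*(\IC)$ and $A(\IC)$ are $2$-connected, hence so is $(G/H)(\IC)$. Therefore $H$ is connected and $\pi_1(H(\IC))=\pi_1(G(\IC))$. This group is torsion free, so the semisimple part of $H$ is simply connected. Its dual is $X^*(H_\IC)=X^*(G)$, on which the Galois action is trivial.
\end{proof}

\begin{proposition}\label{unique}
Two critical pairs $(\lam,\cO)$, $(\lam',\cO')$ of degree one with $\pr\lam=\pr\lam'$ are equal.
\end{proposition}

\begin{proof}
We use primes for the objects attached to the second pair. Let $\chi$ be a dominant character of $P'$, and let $E$ be the irreducible $G$-module with highest weight vector $e_\chi$. By Proposition \ref{struct} there is an equivariant rational map $V\dashrightarrow G/P'\to\IP(E)$. It lifts to a morphism $c:V\to E$ without zeros in codimension one, unique up to a constant. So $c(gv)=\theta(g)^{-1}gc(v)$ for some $\theta\in X^*(G)$.

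On $\Sigma'^*$ we have $c=ue_\chi$, where $u$ is a unit of weight $\chi-\theta$. By \eqref{unit},
$$\lan\chi,\lam'\ran=\lan\theta,\lam'\ran=\lan\theta,\lam\ran .$$
By \eqref{pos}, a component of $c$ along a weight $\chi_1$ of $E$ vanishes on $V_w$ unless $\lan\chi_1,\lam\ran\geq\lan\theta,\lam\ran$. The cell is dominant, so $c$ does not vanish identically on $V_w$. Hence $\lan\chi,\lam\ran\geq\lan\chi,\lam'\ran$.

This inequality extends to real dominant characters of $P'$. Fix a Weyl invariant scalar product on $\fa$ and take $\chi=(\lam',\cdot)$. We get $(\lam',\lam)\geq(\lam',\lam')$. Adding the symmetric inequality gives $\lam=\lam'$.

Finally choose $\chi$ ample on $G/P$. The only weight $\chi_1$ of $E$ with $\lan\chi_1,\lam\ran\geq\lan\chi,\lam\ran$ is $\chi$. So $c$ maps $V_w$ into the line of $e_\chi$, and the general point of $V_w$ lies in $\Sigma'^*$. Thus $\cO$ lies in the closure of $\cO'$, and by symmetry $\cO=\cO'$.
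\end{proof}

\begin{proposition}\label{exist}
Every rational point $\beta$ in the interior of $C$ is of the form $\pr\lam$ for a critical pair $(\lam,\cO)$ of degree one.
\end{proposition}

\begin{proof}
We may work over $\IC$. The proof has three steps.

Step 1. The class $\beta$ is a movable curve class on $\overline X$. By \cite{GKP}, torsion free sheaves on a normal $\IQ$-factorial projective variety have Harder--Narasimhan filtrations with respect to such a class, and reflexive tensor products of semistable sheaves are semistable. Apply this to the bundles $V_X\times^GE$, for all $G$-modules $E$. At the generic point of $X$ we obtain a tensor filtration of a fibre functor, and such a filtration comes from a cocharacter (\cite{SR}, IV.2).

So there are a rational $\lam\in\fa^+$ with $\pr\lam=\beta$ and an equivariant rational map $\phi:V_X\dashrightarrow G/P$ with the following property. Let $D$ be the fibre of $\phi$ over the base point, taken in the domain of definition. It is a $P$-torsor over an open subset of $X$ with complement of codimension at least two, and the Harder--Narasimhan filtration is given by the $D\times^PE_{\geq s}$. Every irreducible $L$-module occurs in some $\operatorname{gr}E$. Hence it gives a semistable bundle, whose slope is its $\lam$-weight.

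The differential of $\phi$ gives a morphism $D\times^P\fr_{\geq0}\to D\times^P\fg/\fp$. It is zero, because the slopes of the source are nonnegative and those of the target are negative. So the closure of the irreducible variety $D$ is $\bP$-stable. It is then the closure of an orbit $\cO$, and $G\times^P\cO\to V$ is birational. Choose $\fc\ni\lam$, and $w$ such that $V_w$ is open in $\cO$. The cell $(\fc,w)$ is dominant, and it remains to show that $\lam\in F_{\fc,w}$.

Step 2. A nonzero regular $B$-semi-invariant on $D$ generates an irreducible $L$-module. It gives a nonzero section of a semistable bundle whose slope is its $\lam$-weight, so this weight is nonnegative. In particular units have $\lam$-weight zero. The product of $D$ with the open cell of $G/P$ is open in $V$, so $\Pic D=0$. Therefore each $B$-stable prime divisor $\Gamma$ of $D$ has a semi-invariant equation, of $\lam$-weight $t_\Gamma\geq0$. A $B$-semi-invariant rational function $f$ on $D$ then has $\lam$-weight $\sum_\Gamma\operatorname{ord}_\Gamma(f)\,t_\Gamma$.

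Step 3. The closure of $V_w$ is normal, and its boundary divisors are the closures of certain $V_{ws_\gamma}$ with $\gamma\in\Phi_w$. Let $t_\gamma$ be the number attached in Step 2 to such a divisor, and put $t_\gamma=0$ if it does not meet $D$. By Chevalley's formula $f_m$ has order $\lan m,\gamma^\vee\ran$ along it. Hence
$$\lam_w=\sum t_\gamma\gamma^\vee\quad\text{in }X_*(S)_\IR .$$
Let $\omega_w$ be the $(\bU\times S)$-invariant volume form on $V_w$. It has weight $d_w$. By the formula for the canonical class of a Schubert variety \cite{Ra}, it has a pole of order $\lan\rho,\gamma^\vee\ran+1$ along the divisor indexed by $\gamma$. Contracting $\omega$ with a basis of $\fg/\fp$ gives a nowhere vanishing volume form $\omega_D$ on $D$, of $\lam$-weight $\lan\kappa+2\rho_G,\lam\ran$.

The function $\omega_D/(f_{\kappa_Y}\omega_w)$ is a unit on $D\cap V_w$. By \eqref{bgamma} its orders along the boundary divisors meeting $D$ are the $-b_\gamma$. By \eqref{kappa} its $\lam$-weight is $\lan\epsilon_w,\lam\ran$. So
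$$\lan\epsilon_w,\lam\ran+\sum b_\gamma t_\gamma=0 .$$
All the terms are nonnegative, the first by Lemma \ref{BK}, so they all vanish. This means that $\lam\in F_{\fc,w}$.
\end{proof}

Divide each $F_{\fc,w}$ into finitely many relatively open rational polyhedral cones on which $\bP$ and $J$ are constant. The objects $\cO$, $\Sigma$, $q$ and the degree are then constant too. Let $\mathcal S$ be the set of those cones $\sigma$ for which the degree is one. By Proposition \ref{unique}, $\pr$ is injective on the span of each $\sigma\in\mathcal S$. We call $\sigma\in\mathcal S$ a \textit{main cone} if $\dim\sigma=r$. By Proposition \ref{exist}, the images of the main cones are open cones whose closures cover $C$.

\begin{definition}\label{Z}
Let $Z\subset X(k)$ be the union of the following sets:
\begin{enumerate}
\item $\pi(V_w(k)\cap V_X)$, for each cell which is not dominant;
\item $\pi(\cO(k)\cap V_X)$, for each critical pair of degree at least two;
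\item the rational points outside the dense open set $\pi\big(G(\cO\cap\Sigma^*)\cap V_X\big)$, for each main cone, with $\Sigma^*$ as in Proposition \ref{struct} (2).
\end{enumerate}
\end{definition}

There are finitely many such sets. A set of type (2) comes from the rational points of the irreducible variety $(\cO\cap V_X)/P$, which is generically finite of degree at least two over $X$. Hence $Z$ is thin.

\section{Equidistribution}

In this Section we prove that rational points equidistribute in the fibres of $q$. We begin with a statement on cones. It is an adelic form of known results on translates of horospheres \cite{MSG}, and we include a proof.

\begin{proposition}\label{cone}
Let $\mu\in X_*(S)_\IR$ vary so that $\lan\omega_j,\mu\ran\to\infty$ for all $j\notin I$. For $\varphi\in C_c(V(\Ad))$, the function
$$\Theta_\varphi(g)=|a_\mu|_V^{-1}\sum_{v\in V(k)}\varphi(a_\mu^{-1}gv)$$
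on $[\bG]$ has integral $\int\varphi$, and it converges to $\int\varphi$ uniformly on compact sets.
\end{proposition}

\begin{proof}
Lift $\mu$ to a real cocharacter of $\bG$ orthogonal to the $\alpha_i$, $i\in I$. Let $\nu_I$ be the invariant probability measure on $[Q^1]\subset[\bG]$. For a bounded continuous $f$ on $[\bG]$, unfolding and Lemma \ref{tam} give
$$\int_{[\bG]}f\,\Theta_\varphi=\int_{\bG(\Ad)/Q^1(\Ad)}\varphi(y)\int f(ya_\mu x)\,d\nu_I(x)\,dy .$$
The case $f=1$ is the first assertion. We claim that $a_\mu\nu_I$ tends to the Haar measure. Then $\Theta_\varphi$ converges weakly to $\int\varphi$. Bounding $\varphi$ by its infimum and supremum over small translates gives convergence on compact sets.

We prove the claim by descending induction on $I$, passing freely to subsequences. We have $\lan\kappa_Y,\mu\ran\to\infty$, and $\kappa_Y$ is a sum of positive roots. So we may assume that $\lan\alpha_j,\mu\ran\to\infty$ for some $j\notin I$. Put $I'=I\cup\{j\}$. Write $\mu=\mu'+\mu''$, with $\mu'$ orthogonal to the roots in $I'$ and $\mu''$ in the span of their coroots. Then $\lan\omega_i,\mu'\ran=\lan\omega_i,\mu\ran$ for $i\notin I'$.

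The group $Q\cap\bM_{I'}$ is a maximal parabolic subgroup of $\bM_{I'}$, and its unipotent radical is the horospherical group expanded by $a_{\mu''}$. By mixing, translates of expanding horospheres equidistribute (\cite{KM}, Proposition 2.2.1, applied by strong approximation to the simple factor containing $\alpha_j$). So $a_{\mu''}[Q^1\cap\bM_{I'}]$ equidistributes in $[\bM_{I'}]$. This convergence is uniform on bounded equicontinuous families of functions. For $f\in C_c([\bG])$, the functions
$$m\mapsto\int_{[\bN']}f(ma_{\mu'}n)\,dn,$$
where $\bN'$ is the unipotent radical of $Q_{I'}$, form such a family. Hence $a_\mu\nu_I-a_{\mu'}\nu_{I'}\to0$, and the induction applies.
\end{proof}

We say that $\lam$ \textit{tends to infinity inside} a relatively open cone $\sigma$ if $|\lam|\to\infty$ and $\lam/|\lam|$ stays in a compact subset of $\sigma$. If $\sigma$ is a main cone, then $\lan\alpha,\lam\ran\asymp|\lam|$ for the roots $\alpha$ of $\bN$, and $\lan\omega_j,\lam_w\ran\asymp|\lam|$ for $j\in J$.

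\begin{proposition}\label{equi}
Let $\lam$ tend to infinity inside a main cone, and let $A$ be the fibre of $q$ over a point of $W^*(k)$. Let $E$ be the set of $v\in(A\cap V_X)(k)$ with $\pi(v)\notin Z$. For $\psi\in C_c(V_X(\Ad))$,
$$|a_\lam|_A^{-1}\sum_{v\in E}\psi(ga_\lam^{-1}v)\longrightarrow\int_{A(\Ad)}\psi(gv)\,dv,$$
uniformly for $g$ in compact subsets of $G(\Ad)$.
\end{proposition}

\begin{proof}
By equicontinuity it suffices to treat $g=1$. First replace $\psi$ by a function $\varphi\geq0$ in $C_c(V(\Ad))$, and $E$ by $(A\cap\cO)(k)$. By strong approximation, $[\bN]$ has a bounded fundamental domain whose finite part is as close to $1$ as we wish. Conjugation by $a_\lam^{-1}$ contracts its infinite part to $1$. By uniform continuity of $\varphi$, it is therefore enough to find the limit of the average over $[\bN]$. By Lemma \ref{avg} this average is
$$|a_\lam|_A^{-1}e^{\lan d_w,\lam\ran}\int_{[\bN]}\sum_{v\in(A\cap\cO)(k)}\varphi(z_\lam^{-1}nv)\,dn .$$
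The factor in front is $|z_\lam|_A^{-1}$, as one sees at a fixed point of $a_\lam z_\lam^{-1}$ in $A\cap\cO$.

The element $z_\lam$ acts trivially on $V'$. So only a fixed finite set of fibres of $V\to V'$ contributes to the sum. Each of them is a cone and meets $\cO$ in a dense open set. By Proposition \ref{cone} and Lemma \ref{thin}, the normalized sum over each fibre tends to the integral over that fibre. Summing over the rational points of the $\bN$-orbit below $A$ and integrating over $[\bN]$, we get $\int_{A(\Ad)}\varphi$.

By Definition \ref{Z} (3) we have $E\subset\cO(k)$. The map $A\cap V_X\to X$ is a torsor, over an open subset, under the connected group $H$. Hence $A(k)\setminus E$ is thin, and by Lemma \ref{thin} the limit is unchanged if we sum over $E$.

Finally, we may assume that $\psi$ is a product of local functions, equal at almost all primes to the characteristic function of the integral points of $V_X$. At the primes of residue characteristic greater than $M$, replace these by the integral points of $V$. This gives $\varphi_M\in C_c(V(\Ad))$. Since $G\times^HA$ is open in $V$, the set $A\setminus V_X$ has codimension at least two in $A$. So $\int_{A(\Ad)}\varphi_M\to\int_{A(\Ad)}\psi$. By Proposition \ref{sieve} of the Appendix, the difference of the normalized sums for $\varphi_M$ and $\psi$ tends to zero when $M$ and $\lam$ tend to infinity, at any rates. This proves the result.
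\end{proof}

\section{Proof of the main theorem}

We first count the points whose heights, with respect to all line bundles, lie in a window of bounded size.

An adelic metric on $\theta\in\Pic X$ gives a continuous function $h_\theta>0$ on $V_X(\Ad)$ with $h_\theta(gv)=|\theta(g)|h_\theta(v)$, whose value at a rational point $v$ is the height of $\pi(v)$. Choose metrics on a basis of $(\Pic X)_\IQ$ containing $\kappa$, and let $\ell:V_X(\Ad)\to\fa_G$ have coordinates $\log h_\theta$. Then $(\pi,\ell)$ identifies $V_X(\Ad)/G(\Ad)^1$ with $X_\pi\times\fa_G$. Dividing $\omega$ by an invariant form of $G$ gives, at a point $v$, a volume element of $X$ of norm $h_\kappa(v)$. The convergence factors for $G$ and for $X$ are inverse to each other. Hence the quotient measure on $X_\pi\times\fa_G$ is $e^{\lan\kappa,y\ran}d\tau\,dy$.

By Lemma \ref{tam}, a point $x\in X(k)\cap X_\pi$ lifts to a single $G(k)$-orbit in $V_X(k)$. So $\ell(x)$ is defined, and $\log\Ht(x)=\lan\kappa,\ell(x)\ran$.

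\begin{theorem}\label{window}
For $\Psi\in C_c(X_\pi\times\fa_G)$ and $\beta\in\fa_G$ set
$$\mathcal M(\beta)=e^{-\lan\kappa,\beta\ran}\sum_{x\in(X(k)\cap X_\pi)\setminus Z}\Psi(x,\ell(x)-\beta).$$
\begin{enumerate}
\item For all $\beta$ we have $\mathcal M(\beta)\ll e^{-\delta\dist(\beta,C)}$.
\item If $\beta$ tends to infinity inside the image of a main cone $\sigma$, then $\mathcal M(\beta)\to\int\Psi(x,y)\,e^{\lan\kappa,y\ran}\,d\tau(x)\,dy$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\Psi\geq0$. Choose $\psi\geq0$ in $C_c(V_X(\Ad))$ whose integral along the orbits of $G(\Ad)^1$ is $\Psi$. The limit claimed in (2) is $\int\psi$. Let $G_\beta=G(\Ad)^1a_\lam^{-1}$, where $\pr\lam=\beta$, and let $\mathcal E=V_X(k)\setminus\pi^{-1}(Z)$. Then
\begin{equation}\label{period}
\mathcal M(\beta)=e^{-\lan\kappa,\beta\ran}\int_{G_\beta/G(k)}\sum_{v\in\mathcal E}\psi(gv)\,dg .
\end{equation}

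Step 1: the upper bound. By reduction theory \cite{PR}, $G_\beta/G(k)$ is covered by a Siegel set. Its elements lie in the sets $Ka_\lam^{-1}$, where $K$ is a fixed compact set and $\lam\in\fa^+\cap\pr^{-1}(\beta)$. The measure in the coordinate $\lam$ is $\ll e^{-\lan2\rho_G,\lam\ran}d\lam$. For $\lam\in\fc$, split the sum in \eqref{period} according to the cells $(\fc,w)$.

Suppose that $V_w$ meets $\mathcal E$. By Definition \ref{Z} the cell is dominant, and $F_{\fc,w}$ is a union of cones of $\mathcal S$. By Proposition \ref{cell} the contribution of the cell is
\begin{equation}\label{tail}
\ll\int_{\fc\cap\pr^{-1}(\beta)}e^{-\lan\epsilon_w,\lam\ran-\delta\dist(\lam_w,C_w)}\,d\lam\ll\int_{\pr^{-1}(\beta)}e^{-\delta\dist(\lam,F_{\fc,w})}\,d\lam .
\end{equation}
For the second inequality use a polyhedral norm. Then $\lan\epsilon_w,\lam\ran+\delta\dist(\lam_w,C_w)$ is homogeneous and piecewise linear on $\fc$. By Lemma \ref{BK} it is nonnegative, with zero set $F_{\fc,w}$.

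Each $\sigma'\in\mathcal S$ lies in the image of a linear section $\iota$ of $\pr$. Therefore
$$\dist(\lam,\sigma')\gg|\lam-\iota(\beta)|+\dist(\beta,\pr\sigma')\qquad\text{for }\pr\lam=\beta .$$
Since $\pr\sigma'\subset C$, this proves (1).

Step 2: unfolding. From now on $\lam\in\sigma$ is the point above $\beta$, and $a=a_\lam$. We use Proposition \ref{struct} (2) for $\sigma$. The set $W^*(k)$ is nonempty, since $\bL(k)$ is dense in $\bL$. The variety $G\times^PW^*$ is homogeneous, and Lemma \ref{tam} applies to $G$ and to the stabilizers. So the $G(k)$-orbits of its rational points correspond bijectively to the $G(\Ad)$-orbits of its adelic points, and they are finite in number. Choose representatives $x_i\in W^*(k)$; they also represent the $L(k)$-orbits in $W^*(k)$. Let $H_i$, $A_i$ and $E_i$ be the stabilizer, the fibre and the set of Proposition \ref{equi} attached to $x_i$.

We have $\mathcal E\subset V^*=G\times^{H_i}A_i$ and $a\in H_i(\Ad)$. Comparing volume forms shows that $e^{\lan\kappa,\beta\ran}$ is $|a|_{A_i}$ divided by the modulus of conjugation by $a$ on $H_i(\Ad)^1$. Hence \eqref{period} unfolds to
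\begin{equation}\label{unfold}
\mathcal M(\beta)=\sum_i\int_{G(\Ad)^1/H_i(\Ad)^1}\int_{H_i(\Ad)^1/H_i(k)}|a|_{A_i}^{-1}\sum_{v\in E_i}\psi(ya^{-1}hv)\,dh\,dy ,
\end{equation}
where the representatives $y$ are chosen measurably and locally boundedly.

As $H_i\subset P$, the element $a^{-1}ha$ stays bounded in $H_i(\Ad)^1$, and it preserves the measure of $A_i(\Ad)$. By Proposition \ref{equi} the integrand tends to $\int_{A_i(\Ad)}\psi(yv)\,dv$, uniformly on compact sets. The quotient $H_i(\Ad)^1/H_i(k)$ has volume one, and $X^*(H_i)=X^*(G)$. So the sum of the integrals of these limits is $\int_{V^*(\Ad)}\psi$. This equals $\int\psi$, because $V\setminus V^*$ has codimension at least two. By Fatou's lemma, $\liminf\mathcal M(\beta)\geq\int\psi$.

Step 3: no mass escapes. Let $\varepsilon>0$. By Step 1 there is a number $b$ such that the part of \eqref{tail} at distance greater than $b$ from $F_{\fc,w}$, summed over the cells, is at most $\varepsilon$ for all $\beta$. Consider a pair $(g,v)$ in the remaining part with $\psi(gv)\neq0$. Then $v\in V_w(k)$, and the Siegel coordinate of $g$ is within distance $b$ of some $\lam_0\in F_{\fc,w}$. Thus $\pr\lam_0=\beta+O(b)$, which lies in $\pr\sigma$ when $\beta$ is large. Proposition \ref{unique} shows that $\lam_0\in\sigma$ and that $V_w$ is contained in the orbit $\cO$ of $\sigma$. Hence
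$$g\in K'a^{-1},\qquad v\in\cO\cap V^*\subset\Sigma^*,$$
with $K'$ compact and independent of $\beta$.

The point $a^{-1}v$ lies in a fixed compact set. The map $q$ is given by a linear projection which is invariant under $a$. So $q(v)$ is a rational point in a fixed compact subset of an adelic vector space, and it belongs to a fixed finite set. Moving $(g,v)$ by one of finitely many elements of $L(k)$, which commute with $a$, and enlarging $K'$, we may assume that $v\in A_i$.

Write $g=yh'a^{-1}=ya^{-1}h$, with $y$ and $h'\in H_i(\Ad)^1$ bounded. Now $H_i=(H_i\cap L)N$, the element $a$ centralizes $L$, and $[N]$ is compact. So $h=ah'a^{-1}$ is bounded modulo $H_i(k)$. We have shown that, up to $\varepsilon$, the integral \eqref{unfold} is carried by a fixed compact set. Hence $\limsup\mathcal M(\beta)\leq\int\psi+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $f\geq0$. Let $\eta\geq0$ be a continuous function on $\fa_G$ with integral one and compact support contained in $|\lan\kappa,y\ran|\leq\varepsilon$. Take $\Psi(x,y)=f(x)\eta(y)$. The sum in Theorem \ref{main} lies between the two integrals
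$$\int_{\lan\kappa,\beta\ran\leq\log\cB\pm\varepsilon}e^{\lan\kappa,\beta\ran}\mathcal M(\beta)\,d\beta .$$
By Lemma \ref{pic} the slice $\lan\kappa,\beta\ran=1$ of $C$ is compact, and its volume is $\alpha(X)$. Almost all of its points lie in the image of a main cone. By Theorem \ref{window} and dominated convergence, the integral of $\mathcal M$ over the hyperplane $\lan\kappa,\beta\ran=t$ is
$$\Big(\alpha(X)\int f\,d\tau\int\eta(y)e^{\lan\kappa,y\ran}\,dy+o(1)\Big)\,t^{r-1}$$
as $t\to\infty$, and it is bounded for $t\leq1$. Multiply by $e^t$, integrate in $t$, and let $\varepsilon\to0$.
\end{proof}

\section{Appendix}

Here we prove the sieve estimate used in Proposition \ref{equi}. For affine space it is due to Ekedahl \cite{Ek}, and Lemma \ref{eke} is a uniform version of the resultant argument found there and in \cite{Po}. We reduce to that case by covering the rational points with boxes in unipotent orbits and in planes.

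All limits are taken along a sequence on which two integers $\Lambda$ and $M$ tend to infinity, at unrelated rates. We fix integral models of the varieties involved; the choice is irrelevant for $M$ large. For a closed subset $\Xi$ and an adelic point $v$, let $\mathcal P(v)$ be the set of primes $\fq$, of residue characteristic $p>M$, at which $v$ is integral and reduces to a point of $\Xi$. Put
$$s^1_\Xi(v)=\min\Big(1,\sum_{\fq\in\mathcal P(v)}\frac1p\Big),\qquad s^2_\Xi(v)=\min\big(1,\#\mathcal P(v)\big).$$
Given a sequence of elements $a$ acting on $A(\Ad)$, a sequence of functions $s:A(k)\to[0,1]$ is \textit{negligible} if
$$\sum_{v\in A(k)\cap a\Omega}s(v)=o(|a|_A)$$
for every compact $\Omega\subset A(\Ad)$.

\begin{lemma}\label{eke}
Let $A_0$ be a quasi-affine variety, let $\phi:A_0\times\IA^m\to\IA^n$ be a morphism, and let $\Xi\subset\IA^n$ be closed. For $i=0,1$ let $\Xi_i$ be the closure of the set of $b\in A_0$ for which $\phi_b^{-1}(\Xi)$ has codimension at most $i$. Suppose that $b\in A_0(k)$ is integral outside a fixed finite set of primes and has logarithmic height $O(\Lambda)$. Then the means over $t\in\{1,\dots,\Lambda^2\}^m$ satisfy
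\begin{align*}
\operatorname{mean}\,s^1_\Xi(\phi_b(t))&\ll s^1_{\Xi_0}(b)+M^{-1}+\Lambda^{-1},\\
\operatorname{mean}\,s^2_\Xi(\phi_b(t))&\ll s^2_{\Xi_0}(b)+s^1_{\Xi_1}(b)+M^{-1}+\Lambda^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
The set $\phi_b^{-1}(\Xi)$ is defined by polynomials of bounded degree and logarithmic height $O(\Lambda)$. Let $\fq$ be a large prime at which $b$ does not reduce into $\Xi_i$. Then these polynomials define a set of codimension greater than $i$ modulo $\fq$. The proportion of $t$ reducing into it is $O(p^{-i-1})$ if $p\leq\Lambda^2$, and $O(\Lambda^{-2})$ otherwise. This accounts for all the primes with $p\leq\Lambda^2$, and for those at which $b$ reduces into $\Xi_0$.

For the first estimate we may assume $b\notin\Xi_0$. Then $\phi_b(t)\notin\Xi$, except for a proportion $O(\Lambda^{-2})$ of the $t$. In that case $\mathcal P(\phi_b(t))$ has $O(\Lambda)$ elements, so the primes with $p>\Lambda^2$ contribute $O(\Lambda^{-1})$.

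For the second estimate we may assume $b\notin\Xi_1$. Taking bounded integral combinations of the equations, we find two coprime equations $f\neq0$ and $g$. After a bounded unimodular change of variables, the leading coefficient of $f$ in $t_m$ is a nonzero constant. Its $O(\Lambda)$ prime divisors contribute $O(\Lambda^{-1})$ by the first paragraph. If $f$ is constant we are done. Otherwise, the resultant of $f$ and $g$ in $t_m$ is a nonzero polynomial in the other variables. It vanishes on a proportion $O(\Lambda^{-2})$ of their values, and each nonzero value has $O(\Lambda)$ prime divisors. For each remaining such prime with $p>\Lambda^2$, only $O(1)$ of the values of $t_m$ are roots of $f$. The total is again $O(\Lambda^{-1})$.
\end{proof}

\begin{lemma}\label{compare}
Let $\mu$ be a sequence of real cocharacters of the maximal torus of $\bG$, with $\lan\alpha_i,\mu\ran\to\infty$ for $i\in I$. Let $a_\mu$ act on $V^\emptyset$ and on $V^I$ by right translation. A sequence of functions on $V^I(k)$ is negligible if and only if its pullback to $V^\emptyset(k)$ is negligible.
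\end{lemma}

\begin{proof}
Write $a_\mu=a'a''$, where $a'$ centralizes $\bM_I$ and $a''\in\bM_I(\Ad)$. Let $F$ be the fibre of $V^\emptyset\to V^I$ over the base point. Then $|a_\mu|_{V^\emptyset}=|a'|_{V^I}|a''|_F$, and Proposition \ref{cone} applies to $a''$ acting on $F$.

A point $v'\in V^I(k)\cap a'\Omega$ is represented by some $\gamma\in\bG(k)$ of the form $\gamma=ca'u$, with $c$ in a fixed compact set and $u\in Q_I^1(\Ad)$. Let $m(v')$ be the class of $u$ in $[\bM_I]$. The rational points above $v'$ are the $\gamma y$ with $y\in F(k)$, and $a_\mu^{-1}$ sends $\gamma y$ to $cu(a''^{-1}y)$. So the number of them in the translate by $a_\mu$ of a given compact set is at most $|a''|_F\,\Theta_\varphi(m(v'))$, for a fixed $\varphi\in C_c(F(\Ad))$.

Let $\mathcal U$ be a small neighbourhood of $1$ in $\bG(\Ad)$. The sets $\mathcal U\gamma$ embed disjointly in $\bG(\Ad)/Q_I^1(k)$. Integrating over them gives, for every measurable $\Psi\geq0$ on $[\bM_I]$,
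\begin{equation}\label{thick}
\sum_{v'}\Psi(m(v'))\ll|a'|_{V^I}\int_{[\bM_I]}\sup_{x\in K}\Psi(xm)\,dm,
\end{equation}
where $K\subset\bM_I(\Ad)$ is a fixed compact set. By Proposition \ref{cone}, the functions $\Theta_{\varphi'}$ with $\varphi'\geq0$ converge pointwise to their integral, hence also in $L^1$. Apply \eqref{thick} to the restriction of $1+\Theta_\varphi$ to the complement of a large compact set. We find that, on both varieties, the points with $m(v')$ outside this set contribute an arbitrarily small multiple of the volume.

When $m(v')$ stays in a compact set, Proposition \ref{cone} shows that the number of points above $v'$ is $\ll|a''|_F$. It is also $\gg|a''|_F$ if the compact subset of $V^\emptyset(\Ad)$ is large enough. The Lemma follows.
\end{proof}

\begin{lemma}\label{conesieve}
Let $\mu\in X_*(S)_\IR$ satisfy $\lan\omega_j,\mu\ran\asymp\Lambda$ for all $j\notin I$. If $c\in\{1,2\}$ and $\Xi\subset V^I$ is closed of codimension at least $c$, then $s^c_\Xi$ is negligible for $a_\mu$.
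\end{lemma}

\begin{proof}
We use descending induction on $I$, the case of a point being trivial. Lift $\mu$ as in the proof of Proposition \ref{cone}. Passing to a subsequence, we have $\lan\alpha_j,\mu\ran\gg\Lambda$ for some $j\notin I$. Put $I'=I\cup\{j\}$. Add to $\mu$ the sum of the positive coroots of $\bM_I$, multiplied by a small constant times $\Lambda$. This does not change the action on $V^I$, and now $\lan\alpha_i,\mu\ran\asymp\Lambda$ for all $i\in I'$.

By Lemma \ref{compare} it suffices to prove the statement on $V^\emptyset$ for this $\mu$. We do so first for $c=1$ and then for $c=2$, each time by noetherian induction on $\Xi\subset V^\emptyset$. Suppose that $\Xi$ is a union of fibres of $V^\emptyset\to V^{\{i\}}$ for every $i\in I'$. Then it is a preimage from $V^{I'}$, and the statement follows from the case of $I'$ and Lemma \ref{compare}.

Otherwise choose $i\in I'$ for which this fails. We use the notation of the previous proof for the set $\{i\}$, so that $F=\IA^2\setminus\{0\}$. As we saw there, we may restrict to the points with $m(v')$ in a compact set. We can then choose $\gamma$ so that $u$ is bounded. Thus $\gamma$ is integral outside a fixed finite set of primes and has logarithmic height $O(\Lambda)$. The relevant vectors $y$ lie in a fixed lattice and in a ball whose radius is exponential in $\Lambda$. They are covered by $O(|a''|_F\Lambda^{-4})$ boxes $y_0+\{1,\dots,\Lambda^2\}^2$.

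Apply Lemma \ref{eke} to the map $((\gamma,y_0),t)\mapsto\gamma(y_0+t)$ and to the closure of $\Xi$ in the ambient sum of fundamental representations. The sets $\Xi_0$ and $\Xi_1$ are preimages of closed subsets of $V^{\{i\}}$, which we denote by the same letters. The preimage of $\Xi_0$ in $V^\emptyset$ is a proper closed subset of $\Xi$. If $c=2$, then $\Xi_1\neq V^{\{i\}}$. By the induction and Lemma \ref{compare}, the right hand sides in Lemma \ref{eke} are negligible on $V^{\{i\}}$. Summing over the boxes gives the result.
\end{proof}

\begin{proposition}\label{sieve}
In the situation of Proposition \ref{equi}, let $c\in\{1,2\}$, and let $\Xi\subset A$ be closed of codimension at least $c$. Then the restriction of $s^c_\Xi$ to $(A\cap\cO)(k)$, extended by zero, is negligible for $a_\lam$.
\end{proposition}

\begin{proof}
Take $\Lambda\asymp|\lam|$, and fix an isomorphism of varieties $n:\IA^m\to\bN$. For $t\in\{1,\dots,\Lambda^2\}^m$ the elements $a_\lam^{-1}n(t)a_\lam$ stay in a compact set. So the sum of $s^c_\Xi$ over $(A\cap\cO)(k)\cap a_\lam\Omega$ is at most
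$$\sum_{b\in(A\cap\cO)(k)\cap a_\lam\Omega'}\operatorname{mean}\,s^c_\Xi(n(t)b),$$
for a larger compact set $\Omega'$. The number of terms is $O(|a_\lam|_A)$, by the first part of the proof of Proposition \ref{equi}, which does not use the sieve. The sets $\Xi_i$ given by Lemma \ref{eke} are $\bN$-stable, of codimension at least $c-i$. We may therefore assume that $\Xi$ is $\bN$-stable.

In this case $s^c_\Xi$ is invariant under any given compact subset of $\bN(\Ad)$, once $M$ is large. So we may average over $[\bN]$ and apply Lemma \ref{avg}. This bounds our sum by
$$e^{\lan d_w,\lam\ran}\sum_{v\in A(k)\cap z_\lam\Omega''}s^c_\Xi(v)$$
for some compact $\Omega''$. Only a fixed finite set of fibres of $V\to V'$ contributes. As $\bN$ permutes the fibres contained in $A$ transitively, $\Xi$ has codimension at least $c$ in each of them. By Lemma \ref{conesieve} the last sum is $o(|z_\lam|_A)$. Since $e^{\lan d_w,\lam\ran}|z_\lam|_A=|a_\lam|_A$, this proves the Proposition.
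\end{proof}

\end{document}
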